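\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cube}{\{-1,1\}^n}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\E}{\mathbf{E}}
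\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\En}{En}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\poly}{poly}

\title{Monotonicity Testing Beyond Product Distributions:\\ Directed Isoperimetry and a Phase Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study monotonicity testing on $\cube$ when distance is measured under a distribution with dependent coordinates. Under the uniform distribution, $\tilde O(\sqrt n/\eps^2)$ queries suffice (Khot, Minzer, Safra~\cite{KMS18}). Under an arbitrary unknown distribution, exponentially many are needed (Halevy, Kushilevitz~\cite{HK05}). We show that for Ising models the nonadaptive query complexity has a sharp phase transition in the spectral width $\lambda_{\max}(J)-\lambda_{\min}(J)$ of the interaction matrix. For every fixed $\delta>0$, width at most $1-\delta$ implies that $\tilde O(\sqrt n/\eps^2)$ queries suffice, for any external field. At width $1+\delta$, there is a model under which $2^{n^{\Omega(1)}}$ nonadaptive queries are necessary, even though the tester knows the model.

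The upper bound comes from dimension-free directed isoperimetric inequalities for non-product measures. These inequalities also hold under repulsive interactions of any strength. In particular, we obtain $\tilde O(\sqrt n/\eps^2)$-query testers under hard-core and antiferromagnetic Ising models of bounded degree at every temperature. We also extend the $\tilde O(n/\eps^2)$-query subcube conditioning tester for monotone distributions (Chakrabarty, Chen, Ristic, Seshadhri, Waingarten~\cite{CCRSW25}) from the uniform reference measure to all of these fully supported measures.
\end{abstract}

\tableofcontents

\section{Introduction}

Monotonicity testing is the problem of deciding, from few queries, whether a function $f\colon\cube\to\{0,1\}$ is monotone or far from monotone~\cite{GGLRS00}. When distance is measured under the uniform distribution, $\tilde O(\sqrt n/\eps^2)$ nonadaptive queries suffice~\cite{KMS18}, and the exponent of $n$ is optimal~\cite{CWX17,CCCPS25}. The analysis rests on \emph{directed isoperimetric inequalities}, which say that a function far from monotone has a large boundary of decreasing edges. Chakrabarty, Chen, Ristic, Seshadhri and Waingarten~\cite{CCRSW25} showed that these inequalities also govern monotonicity testing of distributions with subcube conditioning.

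This theory depends on independence of the coordinates. It extends to product distributions~\cite{CDJS17,BCS23}, but under an arbitrary unknown distribution $2^{\Omega(n)}$ queries are needed~\cite{HK05}. A recent account of the state of the art~\cite{CFHS26} lists just these three cases: uniform, product, and arbitrary. The natural class in which to look for the boundary between them is that of \emph{Ising models},
\[
\mu(x)\ \propto\ \exp\Big(\tfrac12x^\top Jx+\ip{\theta}{x}\Big),
\]
where $J$ is a symmetric matrix and $\theta\in\R^n$ is the external field. There are three reasons for this choice.
\begin{itemize}
\item Ising models are a standard description of dependent high-dimensional data, including in distribution testing~\cite{DDK19,BCSV23}.
\item One parameter, the \emph{width} $\lambda_{\max}(J)-\lambda_{\min}(J)$, measures their distance from independence. Sampling is easy below width $1$~\cite{EKZ22} and NP-hard above it~\cite{GKK24}.
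\item Much of \emph{undirected} isoperimetry has recently been extended to weakly dependent Ising models~\cite{KLMM24,CCZ26}. To our knowledge, no directed counterpart was known.
\end{itemize}

We write $\preceq$ for the coordinate-wise order. For a distribution $\mu$ and $f\colon\cube\to\R$, let
\[
\dist_\mu(f)=\min_{g\text{ monotone}}\ \E_{x\sim\mu}|f(x)-g(x)|.
\]
For Boolean $f$, this is the least $\mu$-mass on which $f$ must be changed to become monotone. A \emph{tester under $\mu$} queries a Boolean function $f$. With probability at least $2/3$, it must accept if $f$ is monotone and reject if $\dist_\mu(f)\ge\eps$. It is \emph{one-sided} if it always accepts monotone functions, and \emph{nonadaptive} if it chooses its queries before seeing any value of $f$. Unless we say otherwise, the tester knows $\mu$. The question of this paper is how much dependence monotonicity testing can withstand.

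\subsection{Our Contributions}

\paragraph{Testing Monotonicity.} Our main results locate the answer at width exactly $1$.

\begin{theorem}[Monotonicity Testing Upper Bound]\label{thm:ub}
Fix $\delta>0$. Under every Ising model of width at most $1-\delta$, with any external field, there is a nonadaptive one-sided monotonicity tester that makes $\tilde O(\sqrt n/\eps^2)$ queries.
\end{theorem}

\begin{theorem}[Monotonicity Testing Lower Bound]\label{thm:lb}
There is an absolute constant $c>0$ such that the following holds for every $\delta>0$ and all sufficiently large $n$. There is an Ising model on $\cube$ of width at most $1+\delta$ under which every nonadaptive monotonicity tester with $\eps=1/200$ makes at least $2^{n^c}$ queries. This holds even with two-sided error.
\end{theorem}

The uniform distribution has width $0$, so the dependence on $n$ in Theorem~\ref{thm:ub} is optimal up to logarithmic factors for nonadaptive testers~\cite{CWX17}, and up to $n^{o(1)}$ for adaptive ones~\cite{CCCPS25}. Theorem~\ref{thm:lb} is unconditional. It concerns nonadaptive testers only, and we leave open the adaptive complexity above the threshold.

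The upper bound holds for a much larger class, in which negative dependence costs nothing. A set is \emph{convex} if it contains $z$ whenever it contains $x$ and $y$ with $x\preceq z\preceq y$. For a distribution $\nu$, define its \emph{attraction matrix} by $A_{ii}(\nu)=0$ and
\[
A_{ij}(\nu)=\max\left\{0,\ \max\ \tanh\left(\frac14\ln\frac{\nu(++)\,\nu(--)}{\nu(+-)\,\nu(-+)}\right)\right\}.
\]
The inner maximum is over the two-dimensional faces in directions $i,j$ that lie in the support of $\nu$, and the signs label the corners of the face. Multiplying $\nu$ by $\exp(\ip\theta x)$ does not change $A(\nu)$. For an Ising model, $A_{ij}=(\tanh J_{ij})^+$, where $t^+=\max\{t,0\}$. All matrix norms below are operator norms.

\begin{definition}\label{def:sub}
A distribution $\mu$ is \emph{$\delta$-subcritical} if $\mu(x)\propto\nu(x)\exp(\frac12x^\top Jx)$, where $\nu$ has convex support, $J$ is positive semidefinite, and
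\[
\|A(\nu)\|+\|J\|\le1-\delta .
\]
It has \emph{degree $\Delta$} if, in addition, $\nu$ is a product of nonnegative factors indexed by the cliques of a graph $G$ on $[n]$ of maximum degree at most $\Delta$. In that case we set $\kappa=\delta^2/(120(\Delta+1))$.
\end{definition}

The following are examples.
\begin{itemize}
\item An Ising model of width at most $1-\delta$ is $\delta$-subcritical of degree $0$. Take $\nu$ to be a product distribution and replace $J$ by $J-\lambda_{\min}(J)\Id$. With high probability, this covers the Sherrington--Kirkpatrick spin glass at any inverse temperature below $1/4$.
\item An Ising model on a graph of degree $\Delta$ is $\delta$-subcritical of degree $\Delta$ if $\Delta\tanh J_{ij}\le1-\delta$ on every edge. Negative couplings may be arbitrarily strong.
\item Every \emph{log-submodular} distribution, meaning $\mu(x)\mu(y)\ge\mu(x\wedge y)\mu(x\vee y)$ for all $x,y$, is $1$-subcritical. This includes the hard-core model at any fugacity, determinantal point processes, and the uniform distribution on any down-set.
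\end{itemize}
A \emph{subcube conditioning query}~\cite{CRS15,BC18} returns a sample conditioned on the values of a chosen set of coordinates.

\begin{theorem}[Testers under Subcritical Distributions]\label{thm:general}
Let $\mu$ be $\delta$-subcritical.
\begin{enumerate}
\item If $\mu$ has degree $\Delta$, there is a nonadaptive one-sided tester under $\mu$ with $\tilde O(\sqrt n/(\kappa\eps)^2)$ queries. If $J=0$, then in place of $\mu$ the tester needs only $G$, $\delta$, and $\tilde O(1/(\kappa\eps))$ subcube conditioning queries to $\mu$.
\item With no degree assumption, there is a nonadaptive one-sided tester with $O(n/(\delta\eps))$ queries. It needs only $\delta$ and $O(n/(\delta\eps))$ independent samples from $\mu$.
\end{enumerate}
\end{theorem}

\paragraph{Directed Isoperimetry.} Let $x^{(i)}$ be $x$ with coordinate $i$ flipped. For $x$ in the support of $\mu$, put
\[
\pi_i(x)=\frac{\mu(x^{(i)})}{\mu(x)+\mu(x^{(i)})},\qquad
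\Gamma^-_\mu f(x)=\sum_{i:\,x_i=-1}\pi_i(x)\Big(\big(f(x)-f(x^{(i)})\big)^+\Big)^2 .
\]

\begin{theorem}[Directed Poincar\'e Inequality]\label{thm:poincare}
If $\mu$ is $\delta$-subcritical, then for every $f\colon\cube\to\R$,
\[
\E_\mu\big[\Gamma_\mu^-f\big]\ \ge\ \delta\cdot\min_{g\text{ monotone}}\E_\mu\big[(f-g)^2\big].
\]
\end{theorem}

The constant is $1$ for the hard-core model at every fugacity. This includes the regime where the undirected Poincar\'e inequality fails by an exponential factor and sampling is NP-hard~\cite{Sly10}. So directed isoperimetry can hold where undirected isoperimetry does not.

The next theorem transfers testers and inequalities from the uniform distribution. For a subcube $Q$, we write $\dist_Q$ for distance under the uniform distribution on $Q$.

\begin{theorem}[Decomposition into Subcubes]\label{thm:cubes}
Let $\mu$ be $\delta$-subcritical of degree $\Delta$. There is a random subcube $Q$ such that a uniform point of $Q$ has law $\mu$ and, for every $f\colon\cube\to\R$,
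\[
\E_Q\big[\dist_Q(f)\big]\ge\kappa\cdot\dist_\mu(f).
\]
\end{theorem}

\begin{corollary}[Directed Talagrand Inequality]\label{cor:tal}
Let $\mu$ be $\delta$-subcritical of degree $\Delta$. For Boolean $f$,
\[
\E_\mu\Big[\sqrt{\Gamma^-_\mu f}\,\Big]\ge\Omega(\kappa)\cdot\dist_\mu(f).
\]
For real-valued $f$, the same holds with $\kappa/\sqrt{\log(2n)}$ in place of $\kappa$.
\end{corollary}

\paragraph{Monotonicity of Distributions.} A distribution $p$ is \emph{monotone relative to $\mu$} if the likelihood ratio $p/\mu$ is monotone. The problem studied in~\cite{CCRSW25} is the case of uniform $\mu$.

\begin{theorem}[Testing Monotonicity of Distributions]\label{thm:dist}
Let $\mu$ be a known $\delta$-subcritical distribution of full support. One can test whether $p$ is monotone relative to $\mu$, or $\eps$-far in total variation from every such distribution, with $\tilde O(n/(\delta\eps^2))$ subcube conditioning queries to $p$. Every query is either an unconditioned sample or conditions on a single edge.
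\end{theorem}

For fixed $\delta$, this matches the $\tilde\Omega(n/\eps^2)$ lower bound of~\cite{CCRSW25} for uniform $\mu$.

\subsection{Main Ideas}

\paragraph{Monotonicity Testing Upper Bound.} An Ising model can be written as a mixture of product distributions. The difficulty is to show that a function far from monotone stays far on a typical component. For variance, the law of total variance says exactly how much is lost under conditioning. Distance to monotonicity has no such formula, because the nearest monotone function changes with the measure.

We work with dual certificates instead. Distance to monotonicity is certified by a nonnegative flow on the upward edges of the cube. The directed Poincar\'e inequality says that some optimal certificate has small electrical energy. Suppose we observe partial information about $x\sim\mu$. Multiplying the flow on each edge by a suitable random factor of mean one gives a certificate for the conditional distribution. The loss is a variance, and this variance is bounded by the energy (Lemma~\ref{lem:observe}).

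We apply this to two observations. A Gaussian observation removes the quadratic interaction. Revealing all coordinates outside a random independent set then leads to the uniform distribution on a subcube.

\paragraph{Directed Isoperimetry.} The argument just described assumes the Poincar\'e inequality, but it also proves it. Removing a small part $M$ of the interaction changes the best constant by at most about $\|M\|$, and these changes add up to $\|J\|$. The base case $J=0$ reduces to two-dimensional faces. On a face, the violations in the two directions can cancel only to the extent that the two coordinates are \emph{positively} correlated (Lemma~\ref{lem:face}). This is why repulsion costs nothing.

\paragraph{Monotonicity Testing Lower Bound.} We build a two-layer poset with exponentially many disjoint induced matchings, each of constant mass. A nonadaptive tester must guess which matching carries the violations. We then realize the poset as the set of ground states of an Ising model. The tester may also query points that are not ground states. To make these queries useless, we let the differences between comparable ground states form an error-correcting code, so that each point of the cube reveals at most one value on the poset. Finally, we replace every spin by a slightly supercritical Curie--Weiss block, which lowers the width to $1+\delta$.

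\subsection{Related Work}

\paragraph{Directed Isoperimetry.} For the uniform distribution, Corollary~\ref{cor:tal} is due to~\cite{KMS18,PRW22} for Boolean functions and to~\cite{CCRSW25} for real-valued functions. We use these results as black boxes. The uniform case of Theorem~\ref{thm:poincare} is due to Fei and Ferreira Pinto Jr.~\cite{FF25}, following the dynamical approach of~\cite{F24}. Our Lemma~\ref{lem:base} extends their face-by-face argument. Its undirected relatives are the Bochner method~\cite{BCDP06} and the spectral form of Dobrushin's condition~\cite{Hay06}. Flows have a long history in monotonicity testing~\cite{LR01,CS25}. Reductions to smaller grids or to the uniform cube were developed for product distributions in~\cite{BCS20,HY22,BKKM23}.

\paragraph{The Spectral Threshold.} Gaussian decompositions yield undirected functional inequalities below width $1$~\cite{BB19,EKZ22,CE22}. Our interpolation in $J$ follows this line of work, in particular the trickle-down view of~\cite{AKV24}, with flows in place of covariances. Computational hardness above width $1$ is studied in~\cite{Kun24,GKK24,RV26}. The use of Curie--Weiss blocks to reduce the width is taken from~\cite{GKK24}.

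\paragraph{Lower Bounds on Posets.} Fischer et al.~\cite{FLNRRS02} introduced the use of Ruzsa--Szemer\'edi graphs in monotonicity testing. Our matchings, defined by a window for a linear form, are a version of their construction. The additional work here is to embed the poset in an Ising model so that queries anywhere in the cube do not help.

\section{Testing Monotonicity}

This section proves Theorem~\ref{thm:general}, which contains Theorem~\ref{thm:ub}. We first analyze the testers assuming Theorems~\ref{thm:poincare} and~\ref{thm:cubes}, and then prove those theorems. The algorithm for part~1 is in Figure~\ref{fig:alg}. Its subroutine draws the subcube of Theorem~\ref{thm:cubes}, and it calls the following tester.

\begin{theorem}[\cite{KMS18}]\label{thm:kms}
Under the uniform distribution on $\{-1,1\}^m$, there is a nonadaptive one-sided monotonicity tester that makes $\tilde O(\sqrt m/\eps^2)$ queries.
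\end{theorem}

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Drawing a subcube.} Here $\mu,\nu,J,G,\Delta$ are as in Definition~\ref{def:sub}.
\begin{enumerate}
\item Draw $x\sim\mu$ and $Z\sim N(0,\Id)$, and set $\omega=J^{1/2}x+Z$. The law of $x$ given $\omega$ is $\mu_\omega(y)\propto\nu(y)\exp(\ip{J^{1/2}\omega}{y})$.
\item Mark each coordinate independently with probability $1/(\Delta+1)$. Let $I$ be the set of marked coordinates with no marked neighbor in $G$.
\item Draw $x'$ from $\mu_\omega$ conditioned on agreeing with $x$ outside $I$. Return the smallest subcube $Q$ containing $x$ and $x'$.
\end{enumerate}
\textbf{Testing.} Let $\eta=\kappa\eps$ and $L=\lceil\log_2(2/\eta)\rceil$.
\begin{enumerate}
\item For each $w\in[L]$, repeat the following $t_w=\lceil 9L/(2^w\eta)\rceil$ times. Draw a subcube $Q$, and run the tester of Theorem~\ref{thm:kms} on $f|_Q$ with parameter $2^{-w}$.
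\item Reject if some run rejects. Otherwise accept.
\end{enumerate}
\end{minipage}}
\caption{Algorithm for Testing Monotonicity under a Subcritical Distribution}\label{fig:alg}
\end{figure}

\begin{claim}
The algorithm is nonadaptive and makes $\tilde O(\sqrt n/\eta^2)$ queries. If $J=0$, it accesses $\mu$ only through $O(L/\eta)$ subcube conditioning queries.
\end{claim}
\begin{proof}
The subcubes do not depend on $f$. Since $2^L\le4/\eta$, the number of queries is $\sum_wt_w\cdot\tilde O(4^w\sqrt n)=\tilde O(\sqrt n/\eta^2)$. The algorithm draws $\sum_wt_w=O(L/\eta)$ subcubes. If $J=0$, then $\mu_\omega=\mu$, so each subcube costs two subcube conditioning queries.
\end{proof}

\begin{lemma}\label{lem:sound}
If $f$ is monotone, the algorithm accepts. If $\dist_\mu(f)\ge\eps$, it rejects with probability at least $0.9$.
\end{lemma}
\begin{proof}
Restrictions of monotone functions are monotone, which gives the first statement. For the second, we use a standard bucketing argument (see~\cite{BRY14}). Every random variable $X\in[0,1]$ satisfies $X\le2^{-L}+\sum_{w\in[L]}2^{-w}\ind[X\ge2^{-w}]$. Hence
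\begin{equation}\label{eq:bucket}
\E X\ge\eta\quad\Longrightarrow\quad\Pr[X\ge2^{-w}]\ge\frac{2^w\eta}{2L}\ \text{ for some }w\in[L].
\end{equation}
By Theorem~\ref{thm:cubes}, this applies to $X=\dist_Q(f)$. For that $w$, each run rejects with probability at least $2^w\eta/(3L)$. So all $t_w$ runs accept with probability at most $\ee^{-3}$.
\end{proof}

This proves part~1 of Theorem~\ref{thm:general}. For part~2, draw $x\sim\mu$ and a uniform $i\in[n]$, and reject if $f$ violates monotonicity on $\{x,x^{(i)}\}$. An edge $\{x,y\}$ is chosen with probability $(\mu(x)+\mu(y))/n$, and $\mu(x)+\mu(y)\ge4\mu(x)\mu(y)/(\mu(x)+\mu(y))$. So one trial rejects with probability at least $\frac4n\E_\mu[\Gamma^-_\mu f]$. By Theorem~\ref{thm:poincare} and \eqref{eq:bool} below, this is at least $\delta\eps/n$ when $\dist_\mu(f)\ge\eps$. Thus $O(n/(\delta\eps))$ trials suffice.

\begin{remark}
In Theorem~\ref{thm:ub}, knowledge of $\mu$ can be replaced by $O(n^2/\eps^2)$ unlabeled samples. With high constant probability, these suffice to learn any Ising model to total variation distance $\eps/8$~\cite{DMR20}. Choose a model $\mu'$ of width at most $1-\delta$ within $\eps/8$ of the estimate, and test under $\mu'$ with parameter $\eps/2$. This works because $|\dist_\mu(f)-\dist_{\mu'}(f)|\le\dtv(\mu,\mu')$ for Boolean $f$.
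\end{remark}

\subsection{The Directed Poincar\'e Inequality}

We regard functions as defined on the support of $\mu$. This loses nothing, since a monotone function on a subset of the cube extends to the whole cube. Inner products and norms of functions are those of $L^2(\mu)$.

An \emph{edge} is a pair $e=(x,y)$ of points of the support with $x\prec y$ that differ in one coordinate. Set
\[
c_e=\frac{\mu(x)\mu(y)}{\mu(x)+\mu(y)},\qquad \partial f(e)=f(x)-f(y),
\]
\[
\cE_\mu(f)=\sum_ec_e\big(\partial f(e)^+\big)^2=\E_\mu[\Gamma^-_\mu f],\qquad D_\mu(f)=\min_{g\text{ monotone}}\|f-g\|^2 .
\]
Rounding $g$ at $1/2$ shows that
\begin{equation}\label{eq:bool}
\tfrac14\dist_\mu(f)\le D_\mu(f)\le\dist_\mu(f)\qquad\text{for Boolean }f.
\end{equation}

Let $\gamma(\mu)$ be the largest $\gamma\in[0,1]$ such that $\gamma D_\mu(f)\le\cE_\mu(f)$ for all $f$. If the support is convex, any two comparable points are joined by an upward path of edges. The monotone function $y\mapsto\max_{x\preceq y}f(x)$ is then within $n\max_e\partial f(e)^+$ of $f$ at every point. Hence $\gamma(\mu)>0$, and $\cE_\mu(f)=0$ only if $f$ is monotone.

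A \emph{flow} is a nonnegative function $F$ on edges. Define
\[
h_i^F(x)=-x_i\,\frac{F(\{x,x^{(i)}\})}{\mu(x)},\qquad h^F=\sum_ih^F_i,\qquad\En(F)=\sum_e\frac{F(e)^2}{c_e},
\]
with $h_i^F(x)=0$ if $x^{(i)}$ is outside the support. Directly from the definitions, for every function $\phi$,
\begin{equation}\label{eq:parts}
\ip{\phi}{h^F}=\sum_eF(e)\,\partial\phi(e),\qquad\sum_i\|h_i^F\|^2=\En(F).
\end{equation}

\begin{lemma}\label{lem:face}
Let $\mu$ have convex support, let $g$ be any function, and let $F(e)=c_e\,\partial g(e)^+$. Then for $i\ne j$,
\[
\ip{h_i^F}{h_j^F}\ge-A_{ij}(\mu)\,\|h_i^F\|\,\|h_j^F\|.
\]
\end{lemma}
\begin{proof}
Take $i=1$ and $j=2$, and drop the superscript $F$. The faces in directions $1,2$ partition the cube. By Cauchy--Schwarz, it suffices to prove the inequality with all sums restricted to one face.

The product $h_1h_2$ is nonnegative at the corners $--$ and $++$. It can be negative at another corner only if both $--$ and $++$ are in the support. In that case the whole face is in the support, by convexity. So we may assume this, and normalize $\mu$ to be a probability distribution on the face. Normalizing does not change $h_1$ or $h_2$.

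Put
\[
w(x)=\frac{x_1x_2}{\mu(x)},\qquad s_1=x_1-\E[x_1\mid x_2],\qquad s_2=x_2-\E[x_2\mid x_1].
\]
The function $w$ is orthogonal to $1,x_1,x_2$, and hence to $s_1$ and $s_2$. The space $\{u:\E[u\mid x_2]=0\}$ has dimension two and contains $h_1$, $w$ and $s_1$. So $h_1=\alpha_1w+\beta_1s_1$, and likewise $h_2=\alpha_2w+\beta_2s_2$.

Let $d_1,d_1'$ be the values of $\partial g$ on the edges in direction $1$ with $x_2=-1$ and $x_2=1$, respectively. Define $d_2,d_2'$ symmetrically. Then
\[
\ip{h_1}{w}=h_1(--)-h_1(+-)-h_1(-+)+h_1(++)=d_1^+-(d_1')^+,\qquad\ip{h_2}{w}=d_2^+-(d_2')^+ .
\]
We have $d_1-d_1'=d_2-d_2'$, and $t\mapsto t^+$ is nondecreasing. Therefore $\alpha_1\alpha_2\ge0$. Also $\beta_1\|s_1\|^2=\ip{h_1}{s_1}=\ip{h_1}{x_1}\le0$, and likewise $\beta_2\le0$. Therefore $\beta_1\beta_2\ge0$.

Let $X_1,X_2$ be the standardized coordinates and let $\rho=\E[X_1X_2]$. The functions $s_1,s_2$ are positive multiples of $X_1-\rho X_2$ and $X_2-\rho X_1$. These have squared norm $1-\rho^2$ and inner product $-\rho(1-\rho^2)$. Thus
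\[
\ip{h_1}{h_2}=\alpha_1\alpha_2\|w\|^2-\rho\,\beta_1\beta_2\|s_1\|\|s_2\|\ge-\rho^+\|h_1\|\|h_2\|.
\]
Finally, let $a,b,c,d$ be the masses of $--,\,+-,\,-+,\,++$. If $\rho>0$, then Cauchy--Schwarz gives
\[
\rho=\frac{ad-bc}{\sqrt{(a+b)(d+c)(a+c)(d+b)}}\le\frac{ad-bc}{(\sqrt{ad}+\sqrt{bc})^2}=\tanh\Big(\frac14\ln\frac{ad}{bc}\Big)\le A_{12}(\mu).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:base}
If $\mu$ has convex support, then $\gamma(\mu)\ge1-\|A(\mu)\|$.
\end{lemma}
\begin{proof}
Let $\gamma_0=1-\|A(\mu)\|$, and assume $\gamma_0>0$. For any $g$, let $F$ be as in Lemma~\ref{lem:face}. Then $\En(F)=\cE_\mu(g)$, so that lemma and \eqref{eq:parts} give
\[
\|h^F\|^2\ge\sum_i\|h_i^F\|^2-\sum_{i\ne j}A_{ij}(\mu)\|h_i^F\|\|h_j^F\|\ge\gamma_0\,\cE_\mu(g).
\]
By \eqref{eq:parts}, the gradient of $\cE_\mu$ at $g$ is $2h^F$. So wherever $\cE_\mu(g)>0$, the gradient of $\sqrt{\cE_\mu}$ has norm at least $\sqrt{\gamma_0}$.

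Fix $f$ and $0<t<\sqrt{\gamma_0}$, and let $g$ minimize $\sqrt{\cE_\mu(g)}+t\|g-f\|$ over all functions. If $\cE_\mu(g)>0$, a small step against the gradient would decrease this objective. Hence $\cE_\mu(g)=0$ and $g$ is monotone. Comparing with the objective at $f$ gives $t^2D_\mu(f)\le t^2\|g-f\|^2\le\cE_\mu(f)$. Let $t\to\sqrt{\gamma_0}$.
\end{proof}

\subsection{Flows and partial observations}

\begin{lemma}\label{lem:dual}
Let $f$ be a real-valued function.
\begin{enumerate}
\item For every distribution $\mu$ and flow $F$, we have $D_\mu(f)\ge2\ip f{h^F}-\|h^F\|^2$.
\item If $\mu$ has convex support, there is a flow $F$ with
\[
\ip f{h^F}=\|h^F\|^2=D_\mu(f)\qquad\text{and}\qquad\En(F)\le D_\mu(f)/\gamma(\mu).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For monotone $g$, \eqref{eq:parts} gives $\ip g{h^F}\le0$. Hence
\[
\|f-g\|^2\ge2\ip{f-g}{h^F}-\|h^F\|^2\ge2\ip f{h^F}-\|h^F\|^2,
\]
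which is part~1.

For part~2, let $g$ be the projection of $f$ onto the convex cone of monotone functions, and let $h=f-g$. Then $\ip hg=0$, and $\ip hm\le0$ for every monotone $m$. In particular, $\ip fh=\|h\|^2=D_\mu(f)$. On real-valued functions $u$ of the edges, define the sublinear functional
\[
N(u)=\frac{\|h\|}{\sqrt{\gamma(\mu)}}\Big(\sum_ec_e\,(u(e)^+)^2\Big)^{1/2}.
\]
For any $\phi$, with projection $m$ onto the cone,
\[
\ip h\phi\le\ip h{\phi-m}\le\|h\|\sqrt{D_\mu(\phi)}\le N(\partial\phi).
\]
Applying this to $\pm\phi$ shows that $\ip h\phi=0$ whenever $\partial\phi=0$. So $\partial\phi\mapsto\ip h\phi$ is a well-defined linear functional dominated by $N$. By the Hahn--Banach theorem, it extends to a functional $u\mapsto\sum_eF(e)u(e)$ dominated by $N$ everywhere.

Taking $u=-\ind_e$ shows that $F(e)\ge0$. Taking $u(e)=F(e)/c_e$ shows that $\En(F)\le\|h\|^2/\gamma(\mu)$. By \eqref{eq:parts}, $h^F=h$.
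\end{proof}

Now let $x\sim\mu$, and let $\omega$ be a random observation with conditional density $\varphi(\omega\mid x)$ with respect to some base measure. Write $\mu_\omega$ for the law of $x$ given $\omega$.

\begin{lemma}\label{lem:observe}
Let $\mu$ have convex support. For each edge $e=(x,y)$, let $\varphi_e$ be a probability density that vanishes wherever $\varphi(\cdot\mid x)$ or $\varphi(\cdot\mid y)$ vanishes. For $e=\{x,x^{(i)}\}$, put $r_i(x,\omega)=\varphi_e(\omega)/\varphi(\omega\mid x)$. Suppose that every flow $F$ satisfies
\begin{equation}\label{eq:var}
\E_{x\sim\mu}\Big[\Var\Big(\sum_ih_i^F(x)\,r_i(x,\omega)\ \Big|\ x\Big)\Big]\le V\cdot\En(F).
\end{equation}
Then for every $f$,
\[
\E_\omega\big[D_{\mu_\omega}(f)\big]\ge\frac{D_\mu(f)}{1+V/\gamma(\mu)}.
\]
\end{lemma}
\begin{proof}
Let $D=D_\mu(f)$, and take $F$ from part~2 of Lemma~\ref{lem:dual}. Let $\varphi(\omega)$ be the marginal density of $\omega$, and define
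\[
F_\omega(e)=F(e)\,\frac{\varphi_e(\omega)}{\varphi(\omega)} .
\]
This is a flow on the edges of the support of $\mu_\omega$. Since $\mu_\omega(x)=\mu(x)\varphi(\omega\mid x)/\varphi(\omega)$, the function $h^{F_\omega}$, formed with respect to $\mu_\omega$, is
\[
H(x,\omega)=\sum_ih_i^F(x)\,r_i(x,\omega).
\]
We have $\E[r_i\mid x]=1$, so $\E[H\mid x]=h^F(x)$. Under the joint law of $(x,\omega)$, it follows that
\[
\E[fH]=D,\qquad\E[H^2]\le D+V\En(F)\le D\,(1+V/\gamma(\mu)).
\]
Apply part~1 of Lemma~\ref{lem:dual} to $\mu_\omega$ and the flow $tF_\omega$, and average over $\omega$. This gives
\[
\E_\omega[D_{\mu_\omega}(f)]\ge2tD-t^2D\,(1+V/\gamma(\mu)).
\]
Take $t=1/(1+V/\gamma(\mu))$.
\end{proof}

The energy behaves well under any observation. The map $(s,t)\mapsto st/(s+t)$ is concave and $\E_\omega[\mu_\omega]=\mu$. Hence
\begin{equation}\label{eq:concave}
\E_\omega[c_e(\mu_\omega)]\le c_e(\mu),\qquad\E_\omega[\cE_{\mu_\omega}(f)]\le\cE_\mu(f).
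\end{equation}

\begin{lemma}\label{lem:gauss}
Let $\mu$ have convex support, let $M$ be positive semidefinite, and let $\omega=M^{1/2}x+Z$ with $Z\sim N(0,\Id)$. Then
\[
\mu_\omega(x)\propto\mu(x)\exp\big(\ip{M^{1/2}\omega}x-\tfrac12x^\top Mx\big),
\]
and Lemma~\ref{lem:observe} applies with $V=\ee^{\|M\|}-1$.
\end{lemma}
\begin{proof}
The formula for $\mu_\omega$ is Bayes' rule. For $e=(x,y)$, let $\varphi_e$ be the density of $N(M^{1/2}(x+y)/2,\Id)$. Let $a_i$ be $-x_i$ times the $i$-th column of $M^{1/2}$. Then $r_i=\exp(\ip Z{a_i}-\|a_i\|^2/2)$. Given $x$, the covariance of $r_i$ and $r_j$ is therefore
\[
\exp(\ip{a_i}{a_j})-1=\sum_{k\ge1}\frac{(B_{ij})^k}{k!},\qquad\text{where }B_{ij}=x_ix_jM_{ij}.
\]
We have $\|B\|=\|M\|$. The $k$-th entrywise power of $B$ is a principal submatrix of $B^{\otimes k}$, so it has norm at most $\|M\|^k$. The covariance matrix thus has norm at most $\ee^{\|M\|}-1$, and \eqref{eq:var} follows from \eqref{eq:parts}.
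\end{proof}

\subsection{The proof of Theorem~\ref{thm:poincare}}

For $t\in[0,1]$ and $\theta\in\R^n$, let
\[
\mu_{t,\theta}(x)\propto\nu(x)\exp\big(\tfrac t2x^\top Jx+\ip\theta x\big),\qquad\gamma_t=\inf_\theta\gamma(\mu_{t,\theta}).
\]
All these distributions have the same convex support. Since $A(\mu_{0,\theta})=A(\nu)$, Lemma~\ref{lem:base} gives $\gamma_0\ge1-\|A(\nu)\|$.

Fix $0<s\le t$ and $\theta$. Let $\mu'=\mu_{t,\theta}$, $\gamma=\gamma(\mu')>0$ and $V=\ee^{s\|J\|}-1$. Apply Lemma~\ref{lem:gauss} to $\mu'$ with $M=sJ$. Each conditional distribution $\mu'_\omega$ has the form $\mu_{t-s,\theta'}$. Together with \eqref{eq:concave}, this gives, for every $f$,
\[
\gamma_{t-s}\cdot\frac{\gamma}{\gamma+V}\,D_{\mu'}(f)\le\gamma_{t-s}\E_\omega\big[D_{\mu'_\omega}(f)\big]\le\E_\omega\big[\cE_{\mu'_\omega}(f)\big]\le\cE_{\mu'}(f).
\]
By the maximality of $\gamma$, we get $\gamma\ge\gamma_{t-s}\gamma/(\gamma+V)$. Dividing by $\gamma$ and rearranging yields $\gamma\ge\gamma_{t-s}-V$. Since $\theta$ was arbitrary,
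\[
\gamma_t\ge\gamma_{t-s}-\big(\ee^{s\|J\|}-1\big).
\]
Apply this $k$ times with $s=1/k$, and let $k\to\infty$. We obtain $\gamma(\mu)\ge\gamma_1\ge1-\|A(\nu)\|-\|J\|\ge\delta$.\qed

\subsection{The proof of Theorem~\ref{thm:cubes}}

We first analyze steps 2 and 3 of the subroutine in Figure~\ref{fig:alg}. We write $D_Q$ for $D$ under the uniform distribution on $Q$.

\begin{lemma}\label{lem:indep}
Let $\mu$ have convex support and factor over the cliques of a graph $G$ of maximum degree at most $\Delta$. Draw $x\sim\mu$, and draw $I,x',Q$ as in steps 2 and 3, with $\mu$ in place of $\mu_\omega$. Let $R$ be the set of free coordinates of $Q$. Then $x$ is uniform on $Q$ given $Q$, and $\Pr[i\in R\mid x]\le\pi_i(x)$. Moreover, for every $f$,
\[
\E_Q[D_Q(f)]\ge\frac{\gamma(\mu)}{10(\Delta+1)}\,D_\mu(f).
\]
\end{lemma}
\begin{proof}
The set $I$ is independent in $G$. So, given $I$ and the coordinates outside it, $x_I$ and $x'_I$ are independent samples from one product distribution. Exchanging $x_i$ and $x_i'$ for any $i$ preserves their joint law and does not change $Q$. Hence $x$ is uniform on $Q$ given $Q$.

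Given $x$ and $I$, each $i\in I$ lies in $R$ independently with probability $\pi_i(x)$. Thus $\Pr[i\in R\mid x]=q_i\pi_i(x)$, where
\[
q_i=\Pr[i\in I]\ge\frac1{\Delta+1}\Big(1-\frac1{\Delta+1}\Big)^{\Delta}\ge\frac1{\ee(\Delta+1)} .
\]

We apply Lemma~\ref{lem:observe} to the observation $Q$. For $e=\{x,x^{(i)}\}$, let $\varphi_e$ be the law of $Q$ given $x$ and the event $i\in R$. This law is the same for both endpoints of $e$, since it is proportional to $\Pr[Q]/|Q|$ on the subcubes containing $e$. With this choice,
\[
r_i=\frac{\ind[i\in R]}{q_i\pi_i(x)} .
\]

Fix $x$. The variance of $r_i$ is at most $\ee(\Delta+1)/\pi_i(x)$. For $i\neq j$, the covariance of $r_i$ and $r_j$ is $\Pr[i,j\in I]/(q_iq_j)-1$. It vanishes if $\Delta=0$. Otherwise, it equals $-1$ for adjacent $i,j$. For nonadjacent $i,j$ with $n_{ij}\le\Delta$ common neighbors, it equals
\[
(1+1/\Delta)^{n_{ij}}-1\le(\ee-1)\,n_{ij}/\Delta .
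\]
Since $\sum_{j\ne i}n_{ij}\le\Delta^2$, the off-diagonal covariances in each row have absolute values summing to at most $\ee\Delta$. Therefore
\[
\Var\Big(\sum_ih_i^F(x)r_i\ \Big|\ x\Big)\le\sum_ih_i^F(x)^2\Big(\frac{\ee(\Delta+1)}{\pi_i(x)}+\ee\Delta\Big).
\]
We have $\mu(x)\pi_i(x)=c_e$ at both endpoints of $e$, so $\sum_i\E_\mu[(h_i^F)^2/\pi_i]=2\En(F)$. Hence \eqref{eq:var} holds with $V=9(\Delta+1)$. Finally, $1+V/\gamma(\mu)\le10(\Delta+1)/\gamma(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubes}]
Draw $x,\omega,Q$ as in Figure~\ref{fig:alg}. By Theorem~\ref{thm:poincare}, $\gamma(\mu)\ge\delta$. Since $\ee^{\|J\|}-1\le2$, Lemma~\ref{lem:gauss} gives
\[
\E_\omega[D_{\mu_\omega}(f)]\ge\frac\delta3\,D_\mu(f).
\]
Each $\mu_\omega$ is $\nu$ with an added external field. It therefore factors over the cliques of $G$, and $\gamma(\mu_\omega)\ge\delta$ by Lemma~\ref{lem:base}. By Lemma~\ref{lem:indep}, the point $x$ is uniform on $Q$ given $(\omega,Q)$, and
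\[
\E_Q[D_Q(f)]\ge\frac{\delta^2}{30(\Delta+1)}\,D_\mu(f).
\]
With \eqref{eq:bool}, this proves the theorem for Boolean $f$.

For real-valued $f$, let $f_t=\ind[f\ge t]$. Under any distribution,
\[
\dist_\mu(f)=\int_\R\dist_\mu(f_t)\,dt,
\]
by the thresholding argument of~\cite{BRY14}. Indeed, thresholding a nearest monotone function gives ``$\ge$''. Integrating nearest monotone Boolean functions for the $f_t$ over $t\in[\min f,\max f]$ gives ``$\le$''. Now apply the Boolean case to each $f_t$ and integrate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tal}]
Let $Q$ have free set $R$, and let $b_i(x)=\ind[x_i=-1]\,((f(x)-f(x^{(i)}))^+)^2$. The known inequalities for the uniform distribution state that
\[
\E_{x\sim Q}\Big[\Big(\sum_{i\in R}b_i(x)\Big)^{1/2}\Big]\ge c'\cdot\dist_Q(f),
\]
where $c'=\Omega(1)$ for Boolean $f$~\cite{KMS18,PRW22} and $c'=\Omega(1/\sqrt{\log(2n)})$ for real-valued $f$~\cite{CCRSW25}. Average over $Q$. By Theorem~\ref{thm:cubes}, the right side becomes at least $c'\kappa\dist_\mu(f)$.

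For $e=\{x,x^{(i)}\}$, Lemma~\ref{lem:indep} and \eqref{eq:concave} give $\mu(x)\Pr[i\in R\mid x]\le\E_\omega[c_e(\mu_\omega)]\le\mu(x)\pi_i(x)$. So by Jensen's inequality conditionally on $x$, the left side becomes at most $\E_\mu[(\Gamma^-_\mu f)^{1/2}]$.
\end{proof}

\section{Lower Bound for Testing Monotonicity}

This section proves Theorem~\ref{thm:lb}. We first prove a lower bound on a weighted poset, and then transfer it to an Ising model. Throughout, $r$ is a large even integer, $d=r/2$, and asymptotic notation refers to $r\to\infty$ with $\delta$ fixed.

\subsection{Preliminaries}

Let $M=r^4$, and let $\ell$ be a prime in $(M,2M]$. Split the set $[M]$ of \emph{cells} into $r$ \emph{rows} of size $r^3$. Define a linear map $\Lambda\colon\Z^M\to\Z^{r+d}$ as follows. The first $r$ coordinates of $\Lambda u$ are the row sums of $u$. The others are the integers
\[
\sum_{j\in[M]}(j^t\bmod\ell)\,u_j,\qquad t=1,\dots,d.
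\]
For a nonnegative vector $u$, let $|u|$ be the sum of its entries. Note that $\Lambda u$ determines $|u|$.

\begin{claim}\label{clm:decode}
If $u,u'\in\Z^M_{\ge0}$ satisfy $\Lambda u=\Lambda u'$ and $|u|\le d$, then $u=u'$.
\end{claim}
\begin{proof}
View $u$ and $u'$ as multisets of the same size in $\mathbb F_\ell$. Their first $d$ power sums agree, and $d<\ell$. By Newton's identities, their elementary symmetric polynomials agree. So they are the multisets of roots of the same polynomial.
\end{proof}

\begin{claim}\label{clm:code}
There is $b\in\Z^{r+d}$, with its first $r$ coordinates equal to $1$, such that
\[
\cV=\{v\in\Z_{\ge0}^M:\Lambda v=b\}
\]
has size at least $(r/2)^{r/2}$. Every $v\in\cV$ is a $0/1$ vector with $|v|=r$. Distinct $v,v'\in\cV$ satisfy $r-\ip v{v'}>d$.
\end{claim}
\begin{proof}
There are $r^{3r}$ nonnegative integer vectors with all row sums equal to $1$. They are $0/1$ vectors, and $\Lambda$ takes at most $(r\ell)^d\le(2r^5)^{r/2}$ values on them. Let $b$ be the most frequent value. For distinct $v,v'\in\cV$, the vectors $(v-v')^+$ and $(v'-v)^+$ are distinct and have the same image under $\Lambda$. By Claim~\ref{clm:decode}, $r-\ip v{v'}=|(v-v')^+|>d$.
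\end{proof}

Our poset is $P=\{0,\dots,r\}^M\times\{0,1\}$. Its only strict relations are
\[
(z,0)\prec(z',1)\quad\Longleftrightarrow\quad z'-z\in\cV .
\]
The \emph{key} of $(z,\sigma)$ is $K(z,\sigma)=\Lambda z-\sigma b$. Thus $(z,0)\prec(z',1)$ if and only if $z\le z'$ and the two points have the same key. Let $\psi$ be the distribution on $P$ under which the $z_j$ are independent $\mathrm{Bin}(r,1/2)$ variables and $\sigma$ is an independent uniform bit.

\subsection{The distributions $\Dyes$ and $\Dno$}

For $v\in\cV$, define
\[
S_v=\Big\{z\in\{0,\dots,r\}^M:\ \frac{r^2}2-d\le\ip vz\le\frac{r^2}2,\ \text{ and }\ \Big|z_j-\frac r2\Big|\le r^{0.6}\text{ whenever }v_j=1\Big\}.
\]
For $z\in S_v$, we call $(z,0)$ and $(z+v,1)$ a \emph{matched pair}. Both points lie in $P$ when $r$ is large, and distinct matched pairs for the same $v$ are disjoint.

To draw $f\colon P\to\{0,1\}$, choose $v\in\cV$ uniformly, and choose an independent uniform bit $\beta_z$ for each $z\in S_v$. Set $f(z,0)=\beta_z$ for $z\in S_v$. Under $\Dyes$, set $f(z+v,1)=\beta_z$. Under $\Dno$, set $f(z+v,1)=1-\beta_z$. At every point outside the matched pairs, set $f(z,\sigma)=\sigma$.

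\begin{lemma}\label{lem:yes}
Every function in the support of $\Dyes$ is monotone on $P$.
\end{lemma}
\begin{proof}
A violation must have the form $(z,0)\prec(z'+v,1)$ with $z,z'\in S_v$. Then $v'=z'+v-z$ lies in $\cV$, and
\[
r-\ip v{v'}=\ip v{z-z'}\le d .
\]
By Claim~\ref{clm:code}, $v'=v$, so $z=z'$. The two points are then matched and have equal values.
\end{proof}

\begin{lemma}\label{lem:no}
With probability $1-o(1)$, a function $f\sim\Dno$ satisfies $\dist_\psi(f)\ge0.01$.
\end{lemma}
\begin{proof}
Fix $v$. Under $\psi$, the sum $\ip vz$ is $\mathrm{Bin}(r^2,1/2)$, whose standard deviation is $d$. By the central limit theorem and Hoeffding's inequality, $\Pr[z\in S_v]\ge0.34$ for large $r$.

For $z\in S_v$, put $t_j=r/2-z_j$. Then $|t_j|\le r^{0.6}$ whenever $v_j=1$, and $\sum_{j:v_j=1}t_j\ge0$. Taylor expansion gives
\[
\ln\frac{\psi(z+v,1)}{\psi(z,0)}=\sum_{j:v_j=1}\ln\frac{1+2t_j/r}{1-2(t_j-1)/r}=\sum_{j:v_j=1}\Big(\frac{4t_j-2}r+O(r^{-1.2})\Big)\ge-2-o(1).
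\]
Give each matched pair the weight $\min\{\psi(z,0),\psi(z+v,1)\}$. The total weight is at least $\frac12\cdot0.34\cdot\ee^{-2-o(1)}\ge0.022$.

Each pair is violated independently with probability $1/2$, and the largest weight is $o(1)$. By Chebyshev's inequality, the violated pairs have total weight at least $0.01$ with probability $1-o(1)$. A monotone function must differ from $f$ on some point of every violated pair.
\end{proof}

\subsection{Indistinguishability of $\Dyes$ and $\Dno$}

\begin{lemma}\label{lem:indist}
For any fixed set of $q$ points of $P$, the distributions of the answers under $\Dyes$ and $\Dno$ have total variation distance at most $q^2/|\cV|$.
\end{lemma}
\begin{proof}
Two points form a matched pair for at most one $v$, namely their difference. So with probability at least $1-q^2/|\cV|$, the set contains no matched pair. Condition on such a $v$. Under both distributions, the queried points that belong to matched pairs receive independent uniform bits. Every other queried point $(z,\sigma)$ receives $\sigma$.
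\end{proof}

\subsection{Embedding the poset in an Ising model}

In this subsection, we use bits in $\{0,1\}$. Every coordinate of a key has absolute value at most $B=2r^9$. Consider the cube whose points $(\xi,\sigma,w)$ consist of:
\begin{itemize}
\item $r$ bits for each cell, together denoted $\xi$, where $z(\xi)_j$ is the number of ones in cell $j$;
\item one bit $\sigma$;
\item a register $w$ with a bit $w_{t,a}$ for each $t\in[r+d]$ and $a\in\{-B,\dots,B\}$.
\end{itemize}
This cube has dimension $k=\poly(r)$. The register \emph{encodes} $K\in\{-B,\dots,B\}^{r+d}$ if $w_{t,a}=\ind[K_t=a]$ for all $t,a$. A point is \emph{valid} if its register encodes $K(z(\xi),\sigma)$. Let $\nu_0$ be the uniform distribution on valid points.

The quadratic polynomial
\[
U(\xi,\sigma,w)=\sum_{t}\Big(\sum_aw_{t,a}-1\Big)^2+\sum_t\Big(K_t(z(\xi),\sigma)-\sum_aa\,w_{t,a}\Big)^2
\]
vanishes on valid points and is at least $1$ elsewhere. So $\nu_1\propto\exp(-kU)$ is an Ising model with coefficients of size $\poly(r)$, and $\dtv(\nu_1,\nu_0)\le(2/\ee)^k=o(1)$.

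\begin{lemma}\label{lem:extend}
Every $f\colon P\to\{0,1\}$ has an associated function $\tilde f\colon\{0,1\}^k\to\{0,1\}$ with the following properties.
\begin{enumerate}
\item Each value of $\tilde f$ is either a constant or one value of $f$, according to a rule that does not depend on $f$.
\item If $f$ is monotone, then so is $\tilde f$.
\item $\dist_{\nu_1}(\tilde f)\ge\dist_\psi(f)-o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a point $X=(\xi,\sigma,w)$, and let $z=z(\xi)$. If $w$ has more than $r+d$ ones, set $\tilde f(X)=1$. If $w$ has at most $r+d$ ones and does not encode a vector, set $\tilde f(X)=0$. Otherwise $w$ encodes some $K$, and we define the \emph{depth} of $X$ to be $|z|-\sum_{t\le r}K_t$.
\begin{itemize}
\item If the depth is at most $d$, look for $(z_0,0)\in P$ with key $K$ and $z_0\le z$. Set $\tilde f(X)=f(z_0,0)$ if it exists, and $\tilde f(X)=0$ otherwise.
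\item If the depth exceeds $d$, look for $(z_1,1)\in P$ with key $K$ and $z_1\ge z$. Set $\tilde f(X)=f(z_1,1)$ if it exists, and $\tilde f(X)=1$ otherwise.
\end{itemize}
In the first case, $\Lambda(z-z_0)=\Lambda z-K$ and $|z-z_0|$ equals the depth. In the second, $\Lambda(z_1-z)=K+b-\Lambda z$ and $|z_1-z|$ equals $r$ minus the depth. Both sizes are at most $d$, so the point we look for is unique by Claim~\ref{clm:decode}. This proves property~1.

For property~2, suppose $X\preceq X'$ with $\tilde f(X)=1$ and $\tilde f(X')=0$, and let $z\le z'$ be their count vectors. The register of $X$ has at least $r+d$ ones, and that of $X'$ has at most $r+d$. So the registers are equal and encode some $K$. The depth of $X$ is at most that of $X'$.

If both depths are at most $d$, the point $z_0$ found for $X$ also serves for $X'$. Then the two values are equal, which is a contradiction. The same argument with $z_1$ applies if both depths exceed $d$. In the remaining case, we have $z_0\le z\le z'\le z_1$ with $f(z_0,0)=1$ and $f(z_1,1)=0$. These two points have the same key, so $f$ is not monotone.

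For property~3, note that $\tilde f(X)=f(z(\xi),\sigma)$ on valid points. Order the bits of each cell uniformly at random. Let $\Theta(z,\sigma)$ be the valid point with bit $\sigma$ in which exactly the first $z_j$ bits of each cell $j$ are ones. The map $\Theta$ preserves order, because comparable points of $P$ have the same key. If $(z,\sigma)\sim\psi$, then $\Theta(z,\sigma)$ has law $\nu_0$. So for every monotone Boolean $g$,
\begin{equation}\label{eq:lift}
\Pr_{\nu_0}[g\ne\tilde f]=\E_\Theta\Big[\Pr_\psi[g\circ\Theta\ne f]\Big]\ge\dist_\psi(f).
\end{equation}
Passing from $\nu_0$ to $\nu_1$ loses $o(1)$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:lb}}

It remains to reduce the width. Return to $\pm1$ spins, and write
\[
\nu_1(s)\propto\ee^{H(s)},\qquad H(s)=\tfrac12s^\top Ws+\ip us,
\]
where the entries of $W$ and $u$ are bounded in absolute value by some $C=\poly(r)$ with $C\ge1$. Let $\beta=1+\delta/2$, and let $m_*$ be the positive solution of $m=\tanh(\beta m)$. Let $N$ be the least odd integer that is at least $(kC)^9$.

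Take $k$ blocks of $N$ spins each, and let $m(x)\in[-1,1]^k$ be the vector of block averages. Define
\[
\mu(x)\ \propto\ \exp\Big(\frac{\beta N}2\|m(x)\|_2^2+H\big(m(x)/m_*\big)\Big).
\]
This is an Ising model with interaction matrix
\[
J=\Big(\beta\,\Id+\frac W{Nm_*^2}\Big)\otimes\frac{\ind\ind^\top}N .
\]
Every eigenvalue of $J$ is either $0$ or within $kC/(Nm_*^2)=o(1)$ of $\beta$. So $\mu$ has width at most $1+\delta$ for large $r$. The diagonal entries of $J$ are $O(1/N)$, so this remains true if one sets them to zero.

Let $\mu_0\propto\exp(\frac{\beta N}2\|m\|_2^2)$, which consists of $k$ independent Curie--Weiss blocks. Let $\mu_1\propto\mu_0\cdot\ee^{H(\sgn m)}$. Under $\mu_0$, the signs of the block averages are uniform. So under $\mu_1$, the signs have law $\nu_1$. Given the signs, the blocks are independent Curie--Weiss blocks conditioned on their signs.

\begin{claim}\label{clm:cw}
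$\dtv(\mu,\mu_1)=o(1)$.
\end{claim}
\begin{proof}
Let $\Phi(t)$ be $\beta t^2/2$ plus the entropy, in nats, of a bit with mean $(1+t)/2$. In one block of $\mu_0$, the total unnormalized weight of the configurations with average $t$ lies between $\ee^{N\Phi(t)}/(N+1)$ and $\ee^{N\Phi(t)}$.

We have $\Phi'(t)=\beta t-\tanh^{-1}t$. So $\Phi$ attains its maximum exactly at $\pm m_*$, and $\Phi''(m_*)<0$. Hence $\Phi(t)\le\Phi(m_*)-c_\beta(|t|-m_*)^2$ on $[-1,1]$, for some $c_\beta>0$. Some attainable average $t$ is within $2/N$ of $m_*$, and it satisfies $N\Phi(t)\ge N\Phi(m_*)-O(1)$.

Call $x$ \emph{good} if $\big||m_i(x)|-m_*\big|\le N^{-1/3}$ for all $i$. It follows that the points that are not good have $\mu_0$-mass $O(kN^2\ee^{-c_\beta N^{1/3}})$. Both $H(m/m_*)$ and $H(\sgn m)$ are $O(k^2C)$ in absolute value everywhere, while $N^{1/3}\ge(kC)^3$. So these points have mass $o(1)$ under both $\mu$ and $\mu_1$. On good points, the two exponents differ by $O(k^2CN^{-1/3})=o(1)$.
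\end{proof}

Given $f\colon P\to\{0,1\}$, define $\hat f(x)=\tilde f(\sgn m(x))$. If $f$ is monotone, so is $\hat f$. A query to $\hat f$ can be answered with at most one query to $f$, at a location that does not depend on $f$.

To bound the distance of $\hat f$, we again use a random order-preserving map. For each block $i$, independently draw counts $a_i^-<N/2<a_i^+$ from the law of the number of $+1$ spins conditioned on each sign. Also order each block uniformly at random. Let $\Theta'(s)$ have $+1$ in exactly the first $a_i^{s_i}$ positions of each block $i$. Then $\Theta'$ preserves order and $\hat f\circ\Theta'=\tilde f$. If $s\sim\nu_1$, then $\Theta'(s)$ has law $\mu_1$. As in \eqref{eq:lift}, we get $\dist_{\mu_1}(\hat f)\ge\dist_{\nu_1}(\tilde f)$. By Claim~\ref{clm:cw} and Lemma~\ref{lem:extend},
\[
\dist_\mu(\hat f)\ge\dist_\psi(f)-o(1).
\]

By Lemmas~\ref{lem:yes} and~\ref{lem:no}, a nonadaptive $q$-query tester under $\mu$ with $\eps=1/200$ therefore distinguishes $\Dyes$ from $\Dno$ with advantage $1/3-o(1)$. Fixing its randomness and applying Lemma~\ref{lem:indist}, we find $q^2/|\cV|\ge1/3-o(1)$. Hence $q\ge\frac12(r/2)^{r/4}$.

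The dimension $kN$ is at most $r^{C_0}$ for an absolute constant $C_0$. Given $n$, choose the largest even $r$ with $r^{C_0}\le n$. Pad the model with independent uniform spins that $\hat f$ ignores. This changes neither the width nor the distance to monotonicity. For large $n$, we obtain $q\ge2^{n^c}$ with $c=1/C_0$.\qed

\section{Testing Monotonicity of Distributions}

This section proves Theorem~\ref{thm:dist}. We use the edge tester of~\cite{CCRSW25}, with each edge compared against $\mu$. The analysis applies Theorem~\ref{thm:poincare} to $\sqrt{p/\mu}$.

For an edge $e=(x,y)$ with $p(x)+p(y)>0$, put
\[
a_e=\frac{p(x)}{p(x)+p(y)},\qquad b_e=\frac{\mu(x)}{\mu(x)+\mu(y)},\qquad s_e=s(a_e,b_e),
\]
where
\[
s(a,b)=\Big(\big(\sqrt{a(1-b)}-\sqrt{b(1-a)}\big)^+\Big)^2\in[0,1].
\]
If $p/\mu$ is monotone, then $a_e\le b_e$ on every such edge. A \emph{random edge} is $\{x,x^{(i)}\}$, where $x\sim p$ and $i\in[n]$ is uniform.

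\begin{lemma}\label{lem:hell}
If $p$ is $\eps$-far from monotone relative to $\mu$, then a random edge satisfies $\E[s_e]\ge\delta\eps^2/n$.
\end{lemma}
\begin{proof}
Let $f=\sqrt{p/\mu}$, so that $\|f\|=1$. Let $g$ be the projection of $f$ onto the monotone cone. Then $g\ge0$, since $g^+$ is monotone and at least as close to $f$. Also $g\ne0$, since $\ip f1>0$. Finally, $\ip fg=\|g\|^2$.

The distribution $p'=g^2\mu/\|g\|^2$ is monotone relative to $\mu$, and $\sum_x\sqrt{p(x)p'(x)}=\|g\|$. The standard bound on total variation in terms of this affinity gives
\[
\eps^2\le\dtv(p,p')^2\le1-\|g\|^2=D_\mu(f).
\]
Direct substitution shows that $c_e(\partial f(e)^+)^2=(p(x)+p(y))\,s_e$. The edge $e=(x,y)$ is drawn with probability $(p(x)+p(y))/n$. Hence $\E[s_e]=\cE_\mu(f)/n\ge\delta\eps^2/n$, by Theorem~\ref{thm:poincare}.
\end{proof}

\begin{claim}\label{clm:coin}
Given an edge $e$ and $\tau\in(0,1)$, there is a test that uses $m$ samples conditioned on $e$ and distinguishes $a_e\le b_e$ from $s_e\ge\tau$ with error probability at most $\ee^{-\tau m/2}$.
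\end{claim}
\begin{proof}
Write $b=b_e$. The function $s(\cdot,b)$ increases strictly and continuously from $0$ to $1-b$ on $[b,1]$. If $\tau>1-b$, the case $s_e\ge\tau$ is impossible. Otherwise, choose $a>b$ with $s(a,b)=\tau$. Then
\[
\sqrt{ab}+\sqrt{(1-a)(1-b)}=\sqrt{1-\tau}.
\]
So the likelihood ratio test between coins of bias $b$ and $a$ has both error probabilities at most $(1-\tau)^{m/2}$. This test compares the number of lower endpoints observed with a threshold. Its error bounds therefore hold for all $a_e\le b$ and all $a_e\ge a$, respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Let $\eta=\delta\eps^2/n$. Define $L$ and $t_w$ from $\eta$ as in Figure~\ref{fig:alg}, and let $T=\sum_wt_w$. For each $w\in[L]$, draw $t_w$ random edges. On each of them, run the test of Claim~\ref{clm:coin} with $\tau=2^{-w}$ and $m=\lceil2^{w+1}\ln(100T)\rceil$. Reject if any test reports $s_e\ge\tau$.

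The number of queries is $O(\sum_wt_w2^w\log(100T))=\tilde O(1/\eta)$. If $p/\mu$ is monotone, a union bound shows that we reject with probability at most $0.01$. If $p$ is $\eps$-far, then by Lemma~\ref{lem:hell} and \eqref{eq:bucket} there is a $w$ for which, with probability at least $1-\ee^{-4}$, one of the $t_w$ edges has $s_e\ge2^{-w}$. The test on that edge rejects with probability at least $0.99$.
\end{proof}

\end{document}
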